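\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\im}{Im}
\newcommand{\wt}{\widetilde}
\newcommand{\VV}{\mathbb V}

\begin{document}

\title{Irreducible components of Severi varieties on Enriques and $K3$ surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the irreducible components of the Severi varieties of curves of degree $d$ and geometric genus $g\geq c\,d^{15/8}$ on an arbitrary Enriques, $K3$ or abelian surface, where $c$ is an absolute constant. The components correspond to nef classes on the surfaces of Kodaira dimension zero that dominate the given one. In particular, in each nef class exactly one component consists of curves that lift to no other such surface.
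\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a smooth complex projective surface and let $\xi\in\NS(S)$ have arithmetic genus $p_a(\xi)$. The \emph{Severi variety} $V^\xi_\delta(S)$ parametrizes the irreducible curves of class $\xi$ whose singularities are exactly $\delta\geq0$ nodes. These curves have geometric genus $g=p_a(\xi)-\delta$. The \emph{Severi problem} asks for the irreducible components of $V^\xi_\delta(S)$. For the plane there is only one, by the theorem of Harris \cite{Ha}.

On a general $K3$ surface the Severi varieties are nonempty by \cite{Ch}. Irreducibility was proved in \cite{Kei,Kem,CD} when $\delta$ is a small fraction of $p_a(\xi)$, at best about one quarter. Bruno and Lelli-Chiesa \cite{BLC} proved it for $g\geq4$ in the primitive class. For the primitive class of a general abelian surface the components were found by Zahariuc \cite{Za}. In both of these situations every curve in the class is integral.

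On an Enriques surface, Ciliberto, Dedieu, Galati and Knutsen showed that each component has dimension $g-1$ or $g$ \cite{CDGK1}. Their study of the symmetric square of an elliptic curve \cite{CDGK2} led them to the existence of components of dimension $g-1$ on a general surface, in classes not divisible by two \cite{CDGK3}. To our knowledge, the Severi problem has remained open here beyond the range of few nodes.

Dedieu \cite{De} observed that rational maps produce additional components. We call a dominant rational map $\pi:S'\dashrightarrow S$ a \emph{cover} if $S'$ is a minimal surface of Kodaira dimension zero. Our main result says that, above a subquadratic genus bound, covers account for all the components.

\begin{thm}\label{thm:main}
There is an absolute constant $c$ with the following property. Let $S$ be a smooth complex projective surface with $2K_S\sim0$ and let $H_0$ be very ample. Let $\xi\in\NS(S)$ have degree $d=H_0\cdot\xi>0$, and assume
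\[ g=p_a(\xi)-\delta\geq c\,d^{15/8}. \]
Then the irreducible components of $V^\xi_\delta(S)$ are in bijection with the isomorphism classes over $S$ of pairs $(\pi,\xi')$, where $\pi:S'\dashrightarrow S$ is a cover and $\xi'\in\NS(S')$ is nef, with
\[ \pi_*\xi'=\xi,\qquad p_a(\xi')\geq g. \]
The general member of the component attached to $(\pi,\xi')$ is the image of a curve of class $\xi'$ that lifts to no further cover. The component has dimension $g$ if $K_{S'}\sim0$, and $g-1$ otherwise.
\end{thm}

Neither $S$ nor $\xi$ is assumed to be general. Along the multiples of an ample class, $p_a(\xi)$ grows like $d^2$, so the theorem treats all but $O(p_a(\xi)^{15/16})$ of the values of $\delta$.

\begin{cor}\label{cor:main}
In the setting of Theorem \ref{thm:main}, let $\xi$ be nef.
\begin{enumerate}
\item[(i)] Exactly one component of $V^\xi_\delta(S)$ has a general member that lifts to no cover of degree greater than one.
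\item[(ii)] Let $S$ be a very general Enriques surface and $g>(p_a(\xi)+2)/3$. Then $V^\xi_\delta(S)$ has two components if $\xi\in2\NS(S)$ and $g\leq(p_a(\xi)+1)/2$, and it is irreducible otherwise.
\end{enumerate}
\end{cor}

In lower genus other covers intervene, such as fibrewise multiplications on elliptic pencils. We do not classify covers. For general $K3$ surfaces see \cite{Ch2,KK}, whose results we do not use.

The proof breaks a curve into two pieces inside a given component and proceeds by induction. The difficulty is that limit curves may have multiple components, where deformation theory gives little information. We control them by a minimum principle for Hodge norms, which rests on the known degeneracy of the Betti form \cite{Mo,ACZ}. We also adapt the argument by which Diaz \cite{Di} bounded complete families of curves, and we exchange nodes by monodromy in the tradition of \cite{Ha}.

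Some lower bound on $g$ is necessary, but the exponent $15/8$ comes from the method. We leave open:

\begin{question}
Does Theorem \ref{thm:main} hold for $g\geq c\,d$?
\end{question}

In \S\ref{sec:prel} we collect facts on deformations and covers, and in \S\ref{sec:min} we prove the minimum principle. Reducible limits are produced in \S\ref{sec:break} and simplified in \S\ref{sec:absorb}. Existence is proved in \S\ref{sec:exist} and uniqueness in \S\ref{sec:proof}.

\section{Deformations and covers}\label{sec:prel}

We fix $S$ and $H_0$ as in Theorem \ref{thm:main}. Let $\wt S\to S$ be the \'etale double cover defined by $K_S$, which is disconnected if $K_S\sim0$. It carries a nowhere vanishing anti-invariant $2$-form $\Omega$.

Let $f:X\to S$ be a map from a connected nodal curve. Put $\eta=f^*K_S$ and $\wt X=X\times_S\wt S$. We call $X$ \emph{twisted} if $\eta$ is nontrivial. A \emph{differential} is a section of $\omega_X\otimes\eta$, and we set $n(X)=h^0(\omega_X\otimes\eta)$. This is $p_a(X)-1$ if $X$ is twisted and $p_a(X)$ otherwise. The residues of a differential are subject only to one linear relation for each untwisted component.

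\begin{lemma}\label{lem:def}
If $f$ is unramified, the space of stable maps is smooth of dimension $n(X)$ at $f$. A general deformation smooths a given node if and only if some differential has nonzero residue there.
\end{lemma}

\begin{proof}
The dimension is at least $n(X)$ at any nonconstant stable map. This is the expected dimension if $X$ is twisted, and the reduced expected dimension on $\wt S$ otherwise \cite{BL}. The normal bundle of $f$ is $\omega_X\otimes\eta$, which gives the first assertion. For the second, apply the first to the partial normalization at the node.
\end{proof}

For a curve $C=\sum m_i\Gamma_i$ on $S$, let $g(C)$ and $n(C)$ be the sums of $g$ and $n$ over the normalizations of the $\Gamma_i$, without multiplicities. They are lower semicontinuous, and $g(C)\leq(\deg C)^2/2$. For an irreducible $Z$ mapping finitely to the Hilbert scheme, $g(Z)$ and $n(Z)$ denote the values at a general point. By \cite{AC} (see also \cite{DS}),
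\begin{equation}\label{eq:dim}
\dim Z\leq n(Z)\leq g(Z).
\end{equation}
We call $Z$ \emph{full} if $\dim Z=n(Z)$. A \emph{Severi family} is a full closed subvariety of the Hilbert scheme with integral general member. By Lemma \ref{lem:def}, the closures of the components of Severi varieties are Severi families. In any full family, the components vary independently in Severi families.

An integral curve is \emph{flexible} if its normalization has gonality at least $100$. We apply such adjectives to a family when they hold for its general member. A curve that degenerates to a curve with a flexible component is flexible. Smooth members of $|110H_0|$ are flexible, and a curve of degree $d$ through $110d+1$ points of one of them contains it. So integral curves of degree $d$ that move in dimension greater than $110d$ are flexible.

On a flexible curve, any divisor of degree less than $50$ imposes independent conditions on differentials. Hence, by the usual tangent space argument \cite{AC,DS}, the general member of a flexible Severi family is nodal, is transverse to any given reduced curve, and has each of its nodes at a general point of $S$.

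\subsection*{Covers}
A curve \emph{lifts} to a generically finite $S'\dashrightarrow S$ if its normalization map factors through $S'$. A family is \emph{primitive} if its general member lifts to no such $S'$ of degree greater than one.

\begin{lemma}\label{lem:cover}
Let $W$ be a flexible Severi family of degree $d$. Among the surfaces to which $W$ lifts there is a largest one, and its minimal model is a cover $S_W\dashrightarrow S$ of degree at most $d^2$. This cover is \'etale along the lifts, which form a primitive Severi family on $S_W$.
\end{lemma}

\begin{proof}
Suppose the general member $C$ lifts to a curve $C'$ on a normal surface finite over $S$. The evaluation map of the universal curve is a submersion. So the finite map has a local section through each point of $C'$, and is \'etale there. Now $C'^2\geq2g(C)-2>0$. On a resolution, the relative canonical divisor is effective and disjoint from $C'$, hence negative definite. So the Kodaira dimension is zero, and this divisor is the exceptional divisor over the minimal model. The Hodge index theorem bounds the degree by $C^2\leq d^2$. Finally, $W$ lifts to a compositum of any two such surfaces.
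\end{proof}

Any cover $\pi:S'\dashrightarrow S$ is \'etale outside a finite set, so $2K_{S'}\sim0$ and $\pi$ takes flexible Severi families to flexible Severi families. On $S'$ we measure degrees by the nef and big class $\pi^*H_0$. If $A$ is a general member of $W$ we write $S_A=S_W$. We call $A$ \emph{linear} if its lift to $S_A$ is smooth.

\begin{lemma}\label{lem:two}
Let $W$ be flexible and primitive. The evaluation map to $S^2$ from the space of its members with two marked points has irreducible general fibre.
\end{lemma}

\begin{proof}
By primitivity, the members with one marked point over a very general $x\in S$ form an irreducible family. Its evaluation map to the blow-up of $S$ at $x$ is a submersion. Let $S'$ be a resolution of the Stein factorization. As above, it is \'etale over the blow-up along the lifts $C'$, so $K_{S'}\cdot C'=1$.

If $S'$ had positive Kodaira dimension, $|mK_{S'}|$ would move for some $m\leq86$, against flexibility. So $S'$ is birational to a cover, and the associated finite map to $S$ is branched only along rational curves. These miss $x$, so this map is \'etale along all of $C'$. Then the nearby members of $W$ lift, and the degree is one.
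\end{proof}

\subsection*{Splittings}
Let $W^\nu$ be the normalization of a Severi family $W$, and let $C_u$ be the curve at $u\in W^\nu$. A \emph{neck} is an ordinary node of $C_u$ that is smoothed at the general nearby point of $W^\nu$.

\begin{defn}
An \emph{$N$-splitting} of $W$ is a point of $W^\nu$ whose curve is a sum $A_1+\dots+A_N$ of general members of flexible Severi families. Its \emph{genus} is $\sum g(A_i)$. It is \emph{tight} if any two of the $A_i$ are joined by at least three necks.
\end{defn}

Normalizing all nodes except the necks gives an unramified stable map. By Lemma \ref{lem:def} this map determines $W$. By Lemma \ref{lem:cover} it lifts to a given cover if and only if $W$ does.

\begin{lemma}\label{lem:triple}
Let $A,B$ be general members of flexible Severi families, with $A$ not linear. Let $x_1,x_2\in A\cap B$ be distinct. Then $(A,B,x_1,x_2)$ specializes to a configuration in which $B$ passes through a node of $A$, forming an ordinary triple point, with $x_1,x_2$ on the two branches of $A$. The configuration is otherwise general.
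\end{lemma}

\begin{proof}
Use the finite models of $S_A$ and $S_B$. Each $x_i$ lies on a component $T_i$ of $S_A\times_SS_B$. The space of quadruples with given $T_1,T_2$ is smooth over $T_1\times T_2$, with irreducible general fibre by Lemma \ref{lem:two}. So it is irreducible. It is therefore enough to find a node of $A$, with branches at $y_1,y_2\in S_A$, and a point $w\in S_B$ with $(y_i,w)\in T_i$. We then take $B$ through $w$.

If $T_1=T_2$, use a node of the lift of $A$. Otherwise a component of $T_1\times_{S_B}T_2$ maps onto a component $T$ of $S_A\times_SS_A$ other than the diagonal. The two pullbacks to $T$ of the lift of $A$ are nef and big, so they meet. This gives the node.
\end{proof}

\begin{lemma}\label{lem:trade}
Let $A+B$ be a $2$-splitting of $W$ with $k$ necks joining $A$ to $B$, where $A$ is not linear. Assume that $A$ is twisted or $W$ is untwisted. Assume also that $k\geq3$, or that $k=2$ and both $A,B$ are twisted. Then $W$ has a $2$-splitting $A^++B$ with $k-1$ such necks, where $A^+$ is a smoothing of $A$ at one node.
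\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:triple} to two of the necks. In the limiting stable map $f:X\to S$, a contracted $\mathbb P^1$ joins the three branches. The obstruction space is dual to the kernel of $H^0(f^*\Omega^1_S\otimes\omega_X)\to H^0(\Omega^1_X\otimes\omega_X)$.

Let $X'$ be $X$ without the contracted component. An element of the kernel restricts on $X'$ to a section of $\eta$ with at most simple poles at the three attaching points. By flexibility it has no poles, so the element vanishes on $\mathbb P^1$. The kernel thus embeds in $H^0(X',\eta)$, which equals $H^0(X,\eta)$ by our assumptions. So the tangent space has dimension at most $n(X)$, and $f$ is a smooth point of the moduli space.

Now $f$ is also a limit of maps in which the node of $A$ and just one of the two necks are glued. Smooth that node by Lemma \ref{lem:def}.
\end{proof}

\section{A minimum principle}\label{sec:min}

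Let $U$ be a normal irreducible complex space and $\mu:\wt U\to U$ a projective resolution. Suppose $\wt U$ carries a family of connected nodal curves $X_y$, with \'etale double covers $\wt X_y$, smooth outside a normal crossing divisor. We write $X_t$ for a general fibre. Let $\VV$ be one of the variations of Hodge structure $H^1(X_t,\mathbb R)$ and $H^1(\wt X_t,\mathbb R)^-$, identified with homology, and let $2m$ be its rank.

Let $N_y\subset\VV$ be the space of vanishing classes at $y\in\wt U$. A class is \emph{flat at} $u\in U$ if it is single valued over a neighbourhood of $u$. It is then orthogonal to $N_y$ for every $y$ over $u$.

\begin{prop}\label{prop:min}
Let $I$ be an isotropic space of dimension $r$ of classes flat at $u$, and let $0\neq\ell\in I^\vee$. Near $u$, every component of the analytic set
\[ P=\mu\bigl(\{y:\ell(I\cap N_y)\neq0\}\bigr) \]
has codimension at most $m-r+1$.
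\end{prop}

\begin{proof}
Restrict the Hodge norm to $I$, and put $\varphi=-\|\ell\|^2$. This is a smooth function outside a proper analytic set $\Delta\subset U$. We use two standard estimates \cite{CKS}: near $y$, classes orthogonal to $N_y$ have bounded norm, and the norms of classes in $N_y$ tend to zero. If $\ell(I\cap N_y)=0$, then $\ell$ is the pairing with a class orthogonal to $N_y$, so $\varphi$ is bounded near $y$. Otherwise $\varphi\to-\infty$ at $y$.

Put $k=m-r$. Choose a symplectic basis whose first $r$ vectors span $I$, with $\ell$ the first coordinate. Let $\tau$ be the period matrix, $\tau'$ its last $k\times k$ block, and $z=(\tau_{1j})_{j>r}$. Then
\[ \varphi=-\im\tau_{11}+(\im z)^t(\im\tau')^{-1}\im z. \]
For fixed $a,b\in\mathbb R^k$, this expression is pluriharmonic along the submanifold $z=a+\tau'b$. These submanifolds have codimension $k$ and pass through every point. So the Levi form of $\varphi$ is not positive definite on any subspace of dimension $k+1$.

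Suppose $P$ has codimension at least $k+2$ at a point $p$. Choose an arc through $p$, not contained in $\Delta$, along which $\varphi\to-\infty$. In a small ball, choose an analytic set $B$ of pure dimension $k+2$ that contains the arc and meets $P$ only at $p$. Then $\varphi\geq-M$ near $\partial B$ for some $M$. Take a holomorphic function on the ball that is nonconstant on the arc. For $x\neq p$ on the arc and close to $p$, let $B'$ be a component through $x$ of its level set in $B$. It has dimension at least $k+1$ and misses $P$, so $\varphi$ is bounded below on it.

Let $h$ be a nonzero holomorphic function on $B'$ with $|h|\leq1$, vanishing on $\Delta$ and on the singular locus. Let $w$ be the coordinates of the ball, with $|w|\leq1$. The function $\varphi-\epsilon\log|h|-\epsilon|w|^2$ attains a minimum on $B'\setminus\{h=0\}$. At an interior minimum the Levi form of $\varphi|_{B'}$ would be positive definite. So the minimum is on the boundary. Letting $\epsilon\to0$ and using continuity gives $\varphi(x)\geq-M$, which is absurd as $x\to p$.
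\end{proof}

In the applications $U$ parametrizes curves on $S$, and $X_t$ is the normalization of a reduced component of the general one. We pass freely to finite covers of $U$, so that stable limits exist over $\wt U$. Let $C$ be the limit cycle of $X_t$ at $u$. A loop in the smooth locus of $C_{\rm red}$ lifts, on all sheets together, to a flat cycle on $X_t$. Intersection numbers get multiplied by the multiplicity of the component. The same holds on $\wt S$. Thus
\begin{equation}\label{eq:flat}
\text{the flat classes contain a nondegenerate subspace of dimension }2m(C),
\end{equation}
where $m(C)$ is $g(C)$ or $n(C)$ according to the choice of $\VV$. These cycles can be chosen away from any finite subset of $S$.

\begin{cor}\label{cor:pinch}
Let $Z_0\subset U$ be irreducible. Suppose that at each point of some open subset of $Z_0$ a nonzero flat class is a vanishing class. Then $Z_0$ lies in an irreducible $Z\subsetneq U$ with
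\[ \codim Z\leq m-m(C)+1-\rho. \]
Here $C$ is the limit of $X_t$ at a very general point of some open subset of $Z$, and $\rho\geq1$ is the dimension of the space of flat classes in $N_y$, for some $y$ over that point.
\end{cor}

\begin{proof}
Take $Z\supset Z_0$ maximal with the same property. Let $I$ be the sum of the flat classes in $N_y$ and a Lagrangian subspace of \eqref{eq:flat}. Take $\ell$ nonzero on the first summand. The components of $P$ are branches of images of closed strata of $\wt U$. Since the point is very general, these images contain $Z$. They have the same property, so they equal $Z$.
\end{proof}

\begin{cor}\label{cor:sep}
Let $a,b$ be disjoint sections of the smooth locus of the curves $X_y$, with local coordinates. Suppose that the cycles on $X_t\setminus\{a,b\}$ flat at $u$ have an intersection form of rank at least $2r$. Then the locus where $a$ and $b$ lie on different components has an image in $U$ whose components near $u$ have codimension at most $g(X_t)-r+1$.
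\end{cor}

\begin{proof}
Join $a$ to $b$ by a handle, plumbed with a constant parameter. Its core $\gamma$ is a vanishing class exactly when $a$ and $b$ lie on different components. Apply Proposition \ref{prop:min} to the new curves, with $I$ spanned by $\gamma$ and a Lagrangian of the given cycles, and with $\ell(\gamma)=1$.
\end{proof}

Now let $x$ be a neck at $u\in W^\nu$. Its vanishing circle gives a flat class $\gamma_x\in H^1(\wt X_t)^-$. The integral $a_x$ of $\Omega$ over a small disc bounding a lift of the circle is holomorphic near $u$. It is a unit times the smoothing parameter, so the node persists exactly where $a_x=0$.

\begin{lemma}\label{lem:period}
Every linear relation among the $\gamma_x$ holds among the $a_x$. If along an irreducible germ through $u$ the class $\gamma_x$ is a combination of the other vanishing cycles, then $x$ persists along the germ.
\end{lemma}

\begin{proof}
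The form $\Omega$ vanishes on curves, and its integrals over vanishing discs tend to zero. So in both cases the function in question is a period of $\Omega$ over a closed rational $2$-cycle. It is therefore constant, and it vanishes at $u$.
\end{proof}

Finally let $A$ be a reduced component of $C_u$. Its normalization, minus finitely many small discs, embeds in $X_t$. Let $R_1,R_2,\dots$ be the components of the complement, other than discs shrinking to a point. Their boundary circles are the \emph{ends} of $A$. They give flat vanishing classes in $H^1(\wt X_t)^-$, and the \emph{rank} of a set of ends is the dimension of their span. Corollary \ref{cor:pinch} and \eqref{eq:dim} give:

\begin{cor}\label{cor:full}
Let $Z_0\subset W^\nu$ be irreducible. Suppose the ends of the reduced components of its general member have positive rank. Then $Z_0$ lies in a full $Z\subsetneq W^\nu$ for which this rank is at most one.
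\end{cor}

\section{Breaking a curve}\label{sec:break}

In this section $V$ is a Severi family of genus $g$ and degree $d$.

\begin{prop}\label{prop:neck}
If $g\geq20d^{7/4}$, then $V^\nu$ has a subvariety of dimension at least $g-10d^{7/4}$ whose general point has a neck joining two distinct reduced flexible components.
\end{prop}

\begin{proof}
Since $g\leq d^2/2$, we have $d\geq40^4$. Put $G=120d$ and $h=\lceil4d^{3/4}\rceil$.

\smallskip\noindent\emph{Step 1: a degenerate curve.}
A smooth $H\in|2hH_0|$ is contained in a family of members of $V$ of codimension at most $2hd+1$. Take a component of the incidence variety that dominates $|2hH_0|$ with fibres of at least this dimension. Specialize $H$ to $H_1+H_2$, with $H_i\in|hH_0|$ very general. We obtain $v_0\in V^\nu$ whose curve $C_0$ contains $H_1+H_2$ and has $g(C_0)\geq g-2hd-2$. Moreover $v_0$ is a limit of points whose curves contain smooth $H$ tending to $H_1+H_2$.

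Call a component of $C_0$ \emph{large} if its genus is at least $G$. Both $H_i$ are large. On a general $F\in|H_0|$, take small discs around the points on the large components. A component of a nearby curve is \emph{essential} if it meets these discs. Its genus is then at least $G$.

We consider normal irreducible germs $U$, finite over $(V^\nu,v_0)$, whose general member has reduced essential components. Put $\df U=g(U)-\dim U$, which is nonnegative by \eqref{eq:dim}.

\smallskip\noindent\emph{Step 2: fixing the ramification.}
We find such a germ with $\df U\leq2d+1$, for which all stable limits at the base point are \'etale over the large components outside one finite set.

Start with a germ $U_0$ of least dimension among those with $\df\leq1$. Suppose $U_j$ has been constructed. Let $c_j$ be the number of essential components of its general member. Let $q_1,\dots,q_{r_j}$ be the points of their normalizations over the discs, so that $c_j\leq r_j\leq d$. We shall arrange that $\df U_j+r_j-2c_j$ never increases. This gives $\df U_j\leq2d+1$.

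Take stable limits with the $q_i$ marked, and let $\Phi\subset\wt U_j$ be the fibre over the base point. The generically leading Taylor coefficient at $q_i$ of an equation of $F$ is a section $\sigma_i$ of a positive power of the cotangent line at $q_i$. This line bundle is nef over $U_j$, because the component carrying $q_i$ is either contracted or of genus at least two, hence stable.

Suppose no $\sigma_i$ vanishes on $\Phi$. Then in every limit over $\Phi$ the preimage of the discs consists of the $q_i$, with unchanged contact orders. By compactness of $\Phi$, no other ramification point or node comes near them. The set of points of a large component over which some limit is not \'etale is thus constructible and not dense. So it is finite, and we stop.

Otherwise the negativity lemma \cite[Lemma 3.39]{KM} shows that the zero divisor of some $\sigma_i$ has a nonexceptional component meeting $\Phi$. Let $U_{j+1}$ be a normalized branch of its image at the base point. If an essential component became multiple on $U_{j+1}$, the genus would drop by at least $G-1$, making $\df U_{j+1}$ negative. So this does not happen.

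In the stable limit at a general point of this divisor, some $q_i$ lies on a contracted component. Call the connected components of the preimage of the discs \emph{clusters}. Each contains a marked point. Form the bipartite graph on the clusters and the essential components, with one edge for each of the $r_{j+1}$ branches.

Suppose this graph has a cycle. Then the circle around a branch in the cycle is a flat vanishing class. It is nonseparating on the curves of $U_j$, hence on those of $U_0$. Corollary \ref{cor:pinch}, for $H^1(X_t)$, gives a proper subvariety of $U_0$ with $\df\leq1$ containing the image of $U_{j+1}$. Its essential components are reduced, since those of $U_{j+1}$ are. This contradicts the choice of $U_0$.

So the graph is a forest with at least $c_j$ trees, and $r_{j+1}-c_{j+1}\leq r_j-c_j$. As $\df U_{j+1}\leq\df U_j+1$, the required inequality holds if $c_{j+1}>c_j$. If $c_{j+1}=c_j$, each cluster has one branch. By stability, a cluster containing a contracted component then has two marked points or positive genus. So $r$ or $g$ drops, and the inequality holds again. The dimension decreases at each step, so the process stops.

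\smallskip\noindent\emph{Step 3: separating the sheets.}
Remove from the large components small discs around the finite set of Step 2 and around the singular points of $(C_0)_{\rm red}$. The part $T$ of the normalized nearby curves lying over the rest is an unramified covering, with at most $d$ connected components. After a finite base change its homology is flat.

Suppose a component $X_t$ of the general member contains two connected components of $T$. At the base point these lie on different components of the stable limit. Apply Corollary \ref{cor:sep} to a section on each of them. Let $U'$ be a component of the resulting locus through the base point. We estimate its codimension at a general point, where $X_t$ has limit $C$.

We can take $r=g(C)$ by \eqref{eq:flat}. If an essential component of $C$ is multiple, we can take $r=g(C)+G-1$. Indeed, the cycles of $T$ over that component whose pushforward to it is zero are orthogonal to those of \eqref{eq:flat}. By Riemann--Hurwitz their intersection form has rank at least $2G-2$. If an essential component becomes multiple in any other way, $g(U')$ drops by a further $G-1$ at least. So $\df U'\leq\df U+1$, and a multiple essential component would give $\df U'\leq\df U+2-G<0$.

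We may therefore repeat the step, at most $d$ times. We get points $w$ arbitrarily near $v_0$ such that each essential component of $C_w$ is reduced and lies over just one large component of $C_0$.

\smallskip\noindent\emph{Step 4: finding the neck.}
By the general position theorem, any $G$ points of $H_1\cap H_2$ are general points of $S$. By \eqref{eq:dim}, a component of $C_0$ of genus $\gamma<G$ contains at most $\gamma$ of them, and $\gamma$ is at most $\sqrt G$ times its degree. As $H_1\cdot H_2\geq16d^{3/2}$, more than $3d$ points of $H_1\cap H_2$ lie only on large components.

Take a small ball around one of these points, and let $X_t$ be a normalized general member of $V$ near $v_0$. Near the boundary sphere, $X_t$ lies in disjoint tubes around the branches of $C_0$. Consider the following property: some connected piece of $X_t$ in the ball meets both the tube of $H_1$ and another tube. Since the tubes are disjoint, it does not change when the radius or $t$ varies slightly. So it is independent of $t$. It holds for $t$ near a curve containing a smooth $H$, as one sees by lifting a path on $H$. Hence it holds near $w$.

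So in each of these balls there is a point where the stable limit at $w$ joins two distinct essential components, by a node or by contracted curves. There are at most $\sqrt d$ essential components, so some pair is joined in three of the balls.

Apply Corollary \ref{cor:sep} to $V^\nu$ and this pair. We obtain a subvariety $Z\ni w$ with $\dim Z\geq g(Z)-2\geq g-10d^{7/4}$. By this inequality, each essential component of its general member moves in dimension at least $G-2$, so it is flexible. One of them, say $A$, is joined to other essential components at three points. With all other components fixed, $A$ still moves in dimension at least $g(A)-2$.

If one of the three points is not an ordinary node of the whole curve, it imposes a linear condition on the differentials tangent to this motion. The condition involves their values at one or two points of $A$ over it. By flexibility, three such conditions would be independent. So one of the points is a neck.
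\end{proof}

Fix a large absolute constant $c_1$. Put $\epsilon_V=2$ if $V$ is twisted and $\epsilon_V=1$ otherwise. We say that $V$ satisfies $(\star)$ if
\[ g\geq\epsilon_V\,c_1\,d^{15/8}. \]
This forces $d\geq c_1^8$. We order Severi families lexicographically by $(\epsilon_V,d)$.

For the rest of this section $V$ satisfies $(\star)$, and we put
\[ \lambda=d^{7/8},\qquad e_1=60\lambda/c_1. \]
A general member $A$ of a Severi family is \emph{good} if $g(A)\geq\frac12c_1\lambda\deg A$, and either $A$ is linear or its family satisfies $(\star)$ and precedes $V$.

\begin{prop}\label{prop:good}
There is a full $Z^+\subset V^\nu$ with $g(Z^+)\geq g-10\lambda^2$, such that any component of degree greater than $d-e_1$ of its general member is good.
\end{prop}

\begin{proof}
Let $Z\subset V^\nu$ have maximal dimension among the subvarieties whose general point $u$ has a neck $x$ joining distinct reduced flexible components $A,B$. By Proposition \ref{prop:neck}, $\dim Z\geq g-10\lambda^2$.

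\smallskip\noindent\emph{Step 1: fullness.}
Suppose $A$ and $B$ are twisted. Cut the neck of $X_t$ and cap it with two discs. Apply Corollary \ref{cor:sep} to the two sides, unless they are already disconnected, and impose $a_x=0$. The resulting locus has dimension at least $g(Z)-2\geq n(Z)$. By maximality $Z$ is full.

Suppose instead that $B$ is untwisted. Replace the degenerating neck by one of constant modulus. For the new curves, $\gamma_x$ is a vanishing class at $u$. Apply Proposition \ref{prop:min} to $H^1(\wt X_t)^-$, with $I$ spanned by $\gamma_x$ and a Lagrangian of \eqref{eq:flat}. Applied at a general point of each component, it shows that the locus where $\gamma_x$ is a vanishing class has full components. Let $Z^+$ be one of them containing $Z$. The node $x$ persists on $Z^+$ by Lemma \ref{lem:period}.

For $\gamma_x$ to be a vanishing class, the two sides of $x$ must lie either on different components, one of them untwisted, or on one untwisted component that becomes twisted when $x$ is glued. In the first case $Z^+=Z$ by maximality. The second case requires that $V$ be twisted and that both $A$ and $B$ be untwisted. We put $Z^+=Z$ whenever $Z$ is full.

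Let $C_1$ be a component of degree $d-e>d-e_1$ of the general member of $Z^+$. It is reduced, and $g(C_1)\geq g-10\lambda^2-e^2\geq0.9g$. It is good if it is linear, or if it is untwisted and $V$ is twisted. Assume neither holds.

If $Z^+\neq Z$, then $C_1$ is twisted, so it is not the component specializing to $A$ and $B$. Specialize only that component as in $Z$, and let the others vary freely. This gives a subvariety containing $Z$ with the same defining property, hence equal to $Z$. So in all cases $C_1$ is a component of the general member of $Z$, varying freely in its Severi family. Choose $Y\in\{A,B\}$ different from $C_1$.

\smallskip\noindent\emph{Step 2: at most two necks join $C_1$ to $Y$.}
Suppose there are three, and rename them $x,x_1,x_2$. Step 1, applied to $x$, shows that $Z$ is full. By Lemma \ref{lem:triple}, $Z$ has a point where $x_1,x_2$ merge with a node of $C_1$ into an ordinary triple point.

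In a ball around this triple point, the nearby curves of $V$ have one node or none. Put $k=2$ or $k=3$ accordingly. Replacing the part of $X_t$ in the ball by three discs lowers $g$ and $n$ by $k$. On the other hand, $k-1$ equations ensure that the branch of $Y$ stays a separate local component. For $k=2$, blow up the moving node. The branch then meets the exceptional curve in an ordinary node, and the equation is its smoothing parameter. For $k=3$, use the following consequence of the implicit function theorem:
\begin{equation}\label{eq:factor}
\begin{array}{c}
\text{a factorization $\alpha\beta$ of a plane curve germ into coprime factors}\\
\text{persists in a family on a locus defined by $\dim\mathcal O/(\alpha,\beta)$ equations.}
\end{array}
\end{equation}

Repeat Step 1 for the neck $x$ on the capped curves, imposing nothing if $\gamma_x=0$ on them. This gives a locus of dimension at least $n(Z)+k$ on which the two sides of $x$ lie on different components. Now impose the $k-1$ equations. The circle on the branch of $Y$ then shrinks, so Lemma \ref{lem:period} still applies when $Y$ is untwisted. We get a locus of dimension at least $n(Z)+1$ on which $x$ is a neck between distinct components. This contradicts maximality.

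\smallskip\noindent\emph{Step 3: the genus of $C_1$.}
To keep $Y$ a separate component, we need one equation at each neck in $Y\cap C_1$ and none at the other points of $Y\cap C_1$. By \eqref{eq:factor} and B\'ezout's theorem, we need at most $e^2$ equations at the remaining intersection points of $Y$. By maximality $\dim Z\geq g-3-e^2$. Hence
\[ g(C_1)\geq g-5e^2\geq g-c_1\lambda e\geq\epsilon_Vc_1(d-e)^{15/8}, \]
and $C_1$ is good.
\end{proof}

\section{Absorbing the residual components}\label{sec:absorb}

\begin{prop}\label{prop:lift}
Let $W$ be a Severi family and let $Z\subset W^\nu$ be full. Suppose its general member is $A+J$, where $A$ is a reduced flexible component whose ends have rank at most one. If the family of $A$ has a tight $N$-splitting of genus $g'$, with $N\geq8$, then $W$ has a tight splitting with at least $N-6$ components and genus at least $g'+g(J)$. If $J=0$, it has one with $N$ components.
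\end{prop}

\begin{proof}
Specialize $A$ to its splitting $A_1+\dots+A_N$, keeping $J$ general. This gives a point $u\in Z$. If $J=0$, it is the required splitting. Assume $J\neq0$.

\smallskip\noindent\emph{Step 1: grouping the components.}
Let $R_i$ be the regions complementary to $A$, as in \S\ref{sec:min}. Let $b_i$ be the number of ends on $R_i$, diminished by one if $R_i$ is untwisted. The rank of the ends is at least $\sum b_i-1$, so $\sum b_i\leq2$. Hence at most four ends lie on regions with $b_i>0$. Every other region is untwisted and has a single end.

Form a first group consisting of the $A_j$ that carry these ends. If $A$ is twisted, add at most three $A_j$ whose union, glued along the necks, is twisted. This is possible because any two $A_j$ are joined. If the group is empty, put any one $A_j$ in it. Each remaining $A_j$ forms a group by itself.

Among the necks of the splitting of $A$, let $x_1,x_2,\dots$ be those not lying within the first group. They cut $X_t$ into one connected piece for each group. Let $\rho$ be the rank of their classes. By Lemma \ref{lem:period} they persist on a subvariety $Z'\ni u$ of codimension at most $\rho$.

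Let $X$ be a stable limit at a general point of $Z'$, and let $X^{(j)}$ be its pieces. Then
\[ n(W)-\rho\leq\dim Z'\leq n(Z')\leq\sum_j n(X^{(j)})=n(W)-\rho. \]
So $Z'$ is full, and differentials on the $X^{(j)}$ have no residues. Let $\Lambda\subset H^0(\omega_X\otimes\eta)$ be the space of differentials without residues. It has dimension $\dim Z'$.

Three nodes joining the same two components always support a differential with a nonzero residue. So the curves of each group are limits of a single component $B_j$, which is reduced and flexible. Let $B\subset X$ be the union of the $B_j$.

We claim that every differential on $X$ is the sum of a differential on $B$ and an element of $\Lambda$. It suffices to match the residues at the $x_i$. This can be done on $B\cap X^{(j)}$ if that curve is twisted, or if $X^{(j)}$ is untwisted. By our choice of groups, the only other possibility is that $j=1$ and $A$ is untwisted. In that case the residue relations on the other pieces imply the required relation on the first.

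It remains to show that the general curve of $Z'$ has no components besides the $B_j$. Suppose it has. Then $B$ meets the rest of $X$ at some node $p$.

\smallskip\noindent\emph{Step 2: a functional that vanishes on $\Lambda$.}
Let $z:S\dashrightarrow\mathbb P^1$ be a general pencil in $|H_0|$. On $X_t$ it has distinct branch values. By Riemann--Hurwitz, at least two ramification points $q_1,q_2$ tend to the connected component through $p$ of the fibre of $X\to S$.

After a base change and a blow-up, we may assume that $X$ lies over a general point of a smooth divisor $\{t=0\}$ dominating $Z'$. We may also assume that the $q_i$ are sections, and that
\[ \theta=z(q_1)-z(q_2) \]
is a unit times a positive power of $t$. Restrict to a general transverse arc, and let $\mathcal E$ be the free $\mathbb C\{t\}$-module of relative differentials.

Contraction with $\Omega$ takes a vector field $\partial$ on the base to an element $v(\partial)\in\mathcal E$. Since $dz$ vanishes along the curve at $q_i$, we have $\partial\theta=\phi(v(\partial))$, where $\phi$ is a linear combination of the evaluations at $q_1$ and $q_2$. Now $v(t\partial_t)\in t\mathcal E$, while $t\partial_t\theta$ is a unit times $\theta$. So $\phi/\theta$ has a pole at $t=0$. Let $\phi_0\neq0$ be its leading coefficient, a functional on $\mathcal E/t\mathcal E$.

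For the coordinate fields $\partial$ along the divisor, $\partial\theta/\theta$ is bounded. The reductions of these $v(\partial)$ span $\Lambda$, because $\dim\Lambda=\dim Z'$. So $\phi_0$ vanishes on $\Lambda$. It also vanishes on the reduction of any element of $\mathcal E$ that is zero at $q_1$ and $q_2$.

\smallskip\noindent\emph{Step 3: the functional is zero.}
Take a regular semistable model of a connected component of the family $\wt X_t$, with central fibre $X_0$. Let $B_0\subset X_0$ be a connected component of the preimage of $B$, including the chains that resolve its nodes. Let $Q$ be the sum of the at most four sections over $q_1,q_2$. They miss these chains.

As in the construction of reduced divisors \cite{BN}, choose a maximal effective divisor $F$, supported on the components of $X_0$ outside $B_0$, such that $M=\mathcal O(Q+F)$ has nonnegative degree on each of those components. Suppose a nonzero section of $M|_{X_0}$ vanished on $B_0$. We could then add to $F$ the components on which it is nonzero, against maximality.

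Moreover $M|_{B_0}=\mathcal O(D)$, where $D$ is effective of degree at most four and lies on components of gonality at least $100$. Hence $h^0(M|_{X_0})=1$. By duality and base change, every section of $\omega\otimes M^{-1}$ on $X_0$ extends to the family. This applies to the sections of $\omega_{B_0}(-D)$, extended by zero.

Pull back any differential on $B$ to $B_0$, and correct it by forms without residues so that it vanishes on $D$. Extend it and take the anti-invariant part. The result is an element of $\mathcal E$ vanishing at $q_1$ and $q_2$. Modulo $\Lambda$, its reduction is a nonzero multiple of the given differential. By Steps 1 and 2 we get $\phi_0=0$, a contradiction.
\end{proof}

\section{Construction of primitive families}\label{sec:exist}

In this section $S'$ is any cover of $S$. Put $k_0=2$ if $K_{S'}\sim0$, and $k_0=1$ otherwise.

Let $L$ be a nef class with $L^2\geq300\deg L>0$. For a curve $E$ with $E^2=0$, the Hodge index theorem gives $L^2\deg E\leq2(L\cdot E)\deg L$. So by \cite{Re} the linear systems of class $L$ are free and birational. The curves of class $L$ form a projective bundle over a component of the Picard scheme. They make up a single Severi family, which is flexible. It is primitive, because the preimage of a nef and big curve under a finite map is connected.

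Put $a=20!$. Call a nef class $H$ \emph{standard} if $H^2=a\deg H>0$.

\begin{lemma}\label{lem:std}
Let $L$ be nef and $M\geq1$ an integer, with $L^2\geq100aM\deg L>0$. There is a standard class $H$ such that $L-MH$ is nef and $H\cdot L\leq40a\deg L$.
\end{lemma}

\begin{proof}
Write $H_0$ also for its pullback. For $0\leq t\leq20aM$, the class $L-tH_0$ is big. Let $P_t+N_t$ be its Zariski decomposition. The support of $N_t$ grows with $t$ and consists of at most nineteen $(-2)$-curves. So it is the same for some $t_1$ and $t_2=t_1+aM$.

Let $H$ be $a$ times the projection of $H_0$ orthogonal to this support. It is integral and standard, and $MH=P_{t_1}-P_{t_2}$. The class $L-MH=P_{t_2}+N_{t_1}+t_1H_0$ is nonnegative on curves outside the support, and agrees with $L$ on curves in it. Finally $MH\cdot L\leq L^2-P_{t_2}^2\leq2t_2\deg L$.
\end{proof}

\begin{prop}\label{prop:exist}
Let $L$ be a nonzero nef class on $S'$, and let $g\leq p_a(L)$.
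\begin{enumerate}
\item[(i)] If $g\geq1000a\deg L$, there is a primitive Severi family of class $L$ and genus $g$.
\item[(ii)] Let $g\geq2000a\deg L$. Let $H$ be standard, with $L-MH$ nef and $MH\cdot L\leq g/2$. Then some such family has a tight splitting $A'+H_1+\dots+H_M$, with $H_i$ smooth of class $H$ and $A'$ primitive of genus at least $g-MH\cdot L$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $\delta=p_a(L)-g$ and $\nu=MH\cdot(L-MH)$. Take $A'$ general in a primitive flexible family of class $L-MH$ with $\delta'$ nodes, and take general $H_i$. Glue all the points $H_i\cap H_j$. Glue also $k$ of the points $A'\cap H_i$, with at least $k_0$ on each $H_i$. By Lemma \ref{lem:def} this curve smooths to a Severi family with $\delta'+\nu-k$ nodes. The family is primitive because $A'$ is. When $\delta'+\nu-k=\delta$ we have
\[ g(A')=g-\tfrac12(MH)^2-k\geq g-MH\cdot L. \]

For (i), take $M=1$, take $H$ from Lemma \ref{lem:std}, and put $\delta'=\max(0,\delta-\nu+k_0)$. If $\delta'>0$, then $k=k_0$ and $A'$ exists by induction on the degree. If $\delta'=0$, it exists by the discussion opening this section. For (ii), put $\delta'=\max(0,\delta-\nu+3M)$, obtain $A'$ from (i), and glue at least three points on each $H_i$.
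\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Take $c=2c_1$. Lemma \ref{lem:cover} attaches a pair $(\pi,\xi')$ to each component, and by Proposition \ref{prop:exist}(i) every pair occurs. A primitive family on $S'$ is twisted exactly when $K_{S'}\not\sim0$, which gives the dimension. It remains to prove the following.

\begin{prop}\label{prop:unique}
Let $V$ satisfy $(\star)$, and let $L$ be the class of its lift to $S'=S_V$. Then this lift is the only primitive Severi family on $S'$ of class $L$ and genus $g$.
\end{prop}

\begin{proof}
We use induction on $(\epsilon_V,d)$ and keep the notation of \S\ref{sec:break}. The family of a good curve $A$ is the only primitive one of its class $L_A$ and genus on $S_A$. This holds by induction, or by \S\ref{sec:exist} if $A$ is linear. So this family has all the splittings of Proposition \ref{prop:exist}(ii).

\smallskip\noindent\emph{Step 1: $V$ has a $2$-splitting of genus at least $0.95g$.}
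Put $W_0=V$, and let $Z_0$ be the full family of Proposition \ref{prop:good}. Suppose we have a Severi family $W_i$ and a full $Z_i\subset W_i^\nu$. If the ends of the reduced components along $Z_i$ have rank at most one, put $Z_i'=Z_i$. Otherwise let $Z_i'\supset Z_i$ be given by Corollary \ref{cor:full}.

We stop if the general member of $Z_i'$ has a good reduced component. If it has none, but has a component of degree greater than $d-e_1$, let $W_{i+1}$ be the Severi family of that component. Let $Z_{i+1}$ be the family of its limits along $Z_i$, which is again full.

The discarded components have total degree less than $e_1$, so $g(Z_i')\geq g-11\lambda^2$. A multiple component of genus $\gamma$ accounts for at least $\gamma-1$ of the lost genus. So the reduced components of $Z_i'$ have total genus at least $g-23\lambda^2$. If all components have degree at most $d-e_1$, some reduced component $A$ therefore satisfies
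\[ \frac{g(A)}{\deg A}\geq\epsilon_Vc_1\lambda-\frac{23\lambda^2}{d}\geq\epsilon_Vc_1(d-e_1)^{7/8}, \]
and is good. Thus we can always either stop or continue. If $Z_i'=Z_i$ we stop, by Proposition \ref{prop:good}. Otherwise $\dim W_{i+1}<\dim W_i$. So the process ends with a good component $A$.

Put $N=6\lceil e_1\rceil+8$. By Lemma \ref{lem:std} and Proposition \ref{prop:exist}(ii), the family of $A$ has a tight $N$-splitting of genus at least
\[ g(A)-40aN\deg A\geq0.99\,g(A). \]
Carry it back along the chain by Proposition \ref{prop:lift}. At most $\lceil e_1\rceil+1$ of the steps have $J\neq0$, since each of these lowers the degree. We obtain a tight splitting of $V$ with at least two components and genus at least $0.95g$. By Lemma \ref{lem:def} we can merge components until two remain.

\smallskip\noindent\emph{Step 2: one of the two components may be taken good.}
Call them $A$ and $B$. Smooth as many as possible of the necks that lie on a single component. At most one remains on each. Suppose $A$ has the larger ratio of genus to degree. It is good if it is linear, or if it is untwisted and $V$ is twisted. Otherwise apply Lemma \ref{lem:trade} until $A$ is linear or at most two necks join $A$ to $B$. In the latter case $g(A)+g(B)\geq g-3$. One of the two ratios is then at least $(g-3)/d\geq\epsilon_Vc_1(d-1)^{7/8}$, and that component is good.

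\smallskip
From now on we regard $V$ and its splittings as lying on $S'$. Put $M=\lceil20\log_2d\rceil$.

\begin{claim}\label{cl:remove}
Let $A+B$ be a $2$-splitting of $V$ of genus at least $0.9g$, with $A$ good. Let $H$ be a standard class on $S_A$, with $L_A-MH$ nef and $MH\cdot L_A\leq g(A)/100$. Then $V$ has a $2$-splitting $E+D$ such that:
\begin{enumerate}
\item[(i)] $D$ is the image of a smooth curve of class $H$;
\item[(ii)] $E$ is primitive on $S'$ and good, with $g(E)\geq g(A)+g(B)-g/100$;
\item[(iii)] if $S_A=S'$, then $E$ is smooth or there are exactly $k_0$ necks.
\end{enumerate}
\end{claim}

\begin{proof}[Proof of the claim]
Every neck of $A+B$ supports a differential having residues at no more than two further necks. Start with the set $\Sigma$ of poles of such a differential at a neck joining $A$ to $B$. Smoothing $\Sigma$ gives a Severi family $V_\Sigma$. If it is not primitive on $S'$, some neck fails to lift to its cover. Add that neck to $\Sigma$, with at most two others, so that $\Sigma$ can still be smoothed. The degree of the cover is at least halved. We reach a primitive $V_\Sigma$ with $|\Sigma|\leq3+6\log_2d$.

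Degenerate $A$ to $A'+H_1+\dots+H_M$. Some $D=H_i$ carries no point of $\Sigma$. Merge the remaining components into a curve $A''$, which is primitive on $S_A$. The residue conditions on $\Sigma$ are the same for $A''+B$ as for $A+B$. So $A''+B$, glued along $\Sigma$, smooths to a Severi family.

This family is primitive. Indeed, suppose it lifts to a cover $S''$ of $S'$. Then $A''$ lifts, so $S_A$ dominates $S''$ compatibly with the lifts. Hence $D$ lifts too, together with its necks on $A''$. So $V_\Sigma$ lifts, and $S''=S'$.

We can now smooth all the necks outside $D$, obtaining a splitting $E+D$ with $E$ primitive. We may assume that $D$ has no neck with itself. Indeed, the necks of $A$ with itself number at most one in both our applications, and we can choose $D$ away from it as well.

Apply Lemma \ref{lem:trade} to $E$ for as long as possible. In the end either $E$ is linear, or the number $k$ of necks is at most two, and equal to $k_0$ if $S_A=S'$. In the latter case $g(E)=g-\frac12a\deg H-k$, so the family of $E$ satisfies $(\star)$. In both cases $E$ is good.
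\end{proof}

\noindent\emph{Step 3: conclusion.}
By Lemma \ref{lem:std}, fix a standard class $H$ on $S'$ with $L-2MH$ nef and $H\cdot L\leq40ad$. It depends only on $L$.

Apply Claim \ref{cl:remove} to the splitting of Step 2, with a class on $S_A$ given by Lemma \ref{lem:std}. We get a splitting $E+D$ on $S'$ such that $L-2[D]$ is nef. Then
\[ [E]-MH=\tfrac12(L-2[D])+\tfrac12(L-2MH) \]
is nef. So we can apply the claim again, to $E+D$ and the class $H$. We get a splitting $E'+D'$ of $V$, with $D'$ smooth of class $H$ and $E'$ primitive and good of class $L-H$.

Let $\delta'$ be the number of nodes of $E'$, and $k$ the number of necks. Then
\[ \delta'+H\cdot(L-H)-k=p_a(L)-g,\qquad k\geq k_0, \]
and either $\delta'=0$ or $k=k_0$. These conditions determine $\delta'$ and $k$. Since $E'$ is good, they determine its family. By the uniform position theorem, the monodromy of $|D'|$ on $E'\cap D'$ is the full symmetric group, so the choice of the $k$ necks is immaterial. By Lemma \ref{lem:def}, the family $V$ is determined by $L$ and $g$.
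\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Part (i) is the case $\pi=\mathrm{id}$ of the theorem. For (ii), the Hodge index theorem gives $(\deg\pi)(g-1)\leq p_a(\xi)-1$, so $\deg\pi\leq2$. A cover of degree two is given by a biregular involution of $S'$ without fixed curves. An isolated fixed point would give a $(-2)$-curve on $S$, and there is none. So $S'$ is the $K3$ cover. For very general $S$ we have $\NS(S')=\pi^*\NS(S)$. Thus $\xi'$ exists exactly when $\xi\in2\NS(S)$. It is then unique, with $p_a(\xi')=(p_a(\xi)+1)/2$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACZ} Y.~Andr\'e, P.~Corvaja, U.~Zannier, \emph{The Betti map associated to a section of an abelian scheme}, Invent. Math. \textbf{222} (2020).

\bibitem{AC} E.~Arbarello, M.~Cornalba, \emph{Footnotes to a paper of Beniamino Segre}, Math. Ann. \textbf{256} (1981).

\bibitem{BN} M.~Baker, S.~Norine, \emph{Riemann--Roch and Abel--Jacobi theory on a finite graph}, Adv. Math. \textbf{215} (2007).

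\bibitem{BLC} A.~Bruno, M.~Lelli-Chiesa, \emph{Irreducibility of Severi varieties on $K3$ surfaces}, arXiv:2112.09398.

\bibitem{BL} J.~Bryan, N.~C.~Leung, \emph{Generating functions for the number of curves on abelian surfaces}, Duke Math. J. \textbf{99} (1999); \emph{The enumerative geometry of $K3$ surfaces and modular forms}, J. Amer. Math. Soc. \textbf{13} (2000).

\bibitem{CKS} E.~Cattani, A.~Kaplan, W.~Schmid, \emph{Degeneration of Hodge structures}, Ann. of Math. \textbf{123} (1986).

\bibitem{Ch} X.~Chen, \emph{Rational curves on $K3$ surfaces}, J. Algebraic Geom. \textbf{8} (1999).

\bibitem{Ch2} X.~Chen, \emph{Self rational maps of $K3$ surfaces}, arXiv:1008.1619.

\bibitem{CD} C.~Ciliberto, Th.~Dedieu, \emph{On the irreducibility of Severi varieties on $K3$ surfaces}, Proc. Amer. Math. Soc. \textbf{147} (2019).

\bibitem{CDGK1} C.~Ciliberto, Th.~Dedieu, C.~Galati, A.~L.~Knutsen, \emph{A note on Severi varieties of nodal curves on Enriques surfaces}, arXiv:1811.06435.

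\bibitem{CDGK2} C.~Ciliberto, Th.~Dedieu, C.~Galati, A.~L.~Knutsen, \emph{Severi varieties on blow-ups of the symmetric square of an elliptic curve}, arXiv:2109.09864.

\bibitem{CDGK3} C.~Ciliberto, Th.~Dedieu, C.~Galati, A.~L.~Knutsen, \emph{Nonemptiness of Severi varieties on Enriques surfaces}, arXiv:2109.10735.

\bibitem{De} Th.~Dedieu, \emph{Severi varieties and self-rational maps of $K3$ surfaces}, Internat. J. Math. \textbf{20} (2009).

\bibitem{DS} Th.~Dedieu, E.~Sernesi, \emph{Equigeneric and equisingular families of curves on surfaces}, Publ. Mat. \textbf{61} (2017).

\bibitem{Di} S.~Diaz, \emph{A bound on the dimensions of complete subvarieties of $\mathcal M_g$}, Duke Math. J. \textbf{51} (1984).

\bibitem{Ha} J.~Harris, \emph{On the Severi problem}, Invent. Math. \textbf{84} (1986).

\bibitem{KK} I.~Karzhemanov, G.~Konovalov, \emph{Rational maps and $K3$ surfaces}, arXiv:1910.06655.

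\bibitem{Kei} Th.~Keilen, \emph{Irreducibility of equisingular families of curves}, Trans. Amer. Math. Soc. \textbf{355} (2003).

\bibitem{Kem} M.~Kemeny, \emph{The universal Severi variety of rational curves on $K3$ surfaces}, Bull. London Math. Soc. \textbf{45} (2013).

\bibitem{KM} J.~Koll\'ar, S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.

\bibitem{Mo} N.~Mok, \emph{Aspects of K\"ahler geometry on arithmetic varieties}, Proc. Sympos. Pure Math. \textbf{52}, Part 2, 1991.

\bibitem{Re} I.~Reider, \emph{Vector bundles of rank $2$ and linear systems on algebraic surfaces}, Ann. of Math. \textbf{127} (1988).

\bibitem{Za} A.~Zahariuc, \emph{The Severi problem for abelian surfaces in the primitive case}, J. Math. Pures Appl. \textbf{158} (2022).

\end{thebibliography}

\end{document}
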